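# Dynamical mean-field analysis of the quantum Sherrington–Kirkpatrick model: Continuous spectrum and return to equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** An isolated many-body quantum system is expected to act as a heat bath for its own parts, but this has seldom been proved in the presence of interactions. We study the question for the unitary dynamics of the Sherrington–Kirkpatrick spin glass in a transverse field, in the thermodynamic limit. At every positive temperature, field and coupling, we show that the spectrum of the spin autocorrelation is absolutely continuous away from zero frequency, with an explicit bound on its density. We then show that the model returns to equilibrium after every local perturbation if and only if its replica overlap vanishes. The dynamical and static transitions therefore coincide. The proof represents the memory in the dynamical mean-field theory (DMFT) equations by a bath of auxiliary modes, and reduces the long-time limit to a scalar Gaussian channel. It uses no small parameter and no mixing hypothesis.

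## 1 Introduction

A basic expectation of statistical mechanics is that a large closed system, disturbed locally from thermal equilibrium, relaxes back under its own unitary evolution [Ro]. This *return to equilibrium* has been proved for quasi-free systems such as the XY chain [Ar], and for small systems attached to an external reservoir [JP, BFS]. For closed interacting systems it is largely open, and with disorder it may fail because of many-body localization.

We consider the standard mean-field model of a disordered quantum magnet,
$$H_N=-J\sum_{i<j}G_{ij}Z_iZ_j-\Gamma\sum_{i=1}^N X_i. \tag{1.1}$$
Here $X_i,Y_i,Z_i$ are Pauli matrices, and $G$ is symmetric with zero diagonal and independent $\mathcal N(0,1/N)$ entries above the diagonal.

The ergodic properties of (1.1) have been debated. In the related random energy and $p$-spin models, the dynamics is predicted to freeze strictly inside the paramagnetic phase [LPS, BLPS]. For (1.1) itself, exact diagonalization places a localization transition near the spin-glass transition [MNG], while other simulations suggest an ergodic region inside the glass phase [MRC]. This leaves two questions about the thermodynamic limit.

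1. *Spectral type.* Can a spin keep oscillating forever, or does its autocorrelation have continuous spectrum?
2. *Location of the dynamical transition.* For which parameters does the system return to equilibrium? Is there a paramagnetic region in which it does not?

We answer both, using an idea that Fan, Ko, Loureiro, Lu and Shen [FKLLS] developed for Langevin sampling in Bayesian regression. They write the DMFT correlation as the Laplace transform of a spectral measure and obtain the response from the fluctuation-dissipation relation. The memory is then replaced by independent auxiliary modes. The part of the noise that does not decay becomes a static Gaussian field, and the long-time state is the posterior of a scalar channel in this field.

Their modes are dissipative, and their spectral measures have a gap, which comes from a log-Sobolev inequality. Our modes are harmonic oscillators and no gap is available. Relaxation comes instead from self-consistency: the bath has the same spectral measure as the spin, so it absorbs at every frequency at which the spin moves.

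### 1.1 Summary of results

1. For all $\beta,\Gamma,J\in(0,\infty)$, the limiting spectral measure of a spin has no singular part except possibly an atom at zero. The absorptive part of its susceptibility is at most $1/J$.
2. Whenever the replica overlap vanishes, local real-time correlations converge to those of a self-consistent spin–boson system, and this system is mixing.
3. Whenever the overlap does not vanish, the atom at zero is positive. Return to equilibrium therefore holds exactly in the paramagnetic phase.

### 1.2 Further related literature

The imaginary-time mean-field equation goes back to Bray and Moore [BM]. See [MH, RG] for its nonrigorous analysis and its interpretation as a spin coupled to a bath. The rigorous work on (1.1) that we know concerns statics. The overlap vanishes for $\beta J<1$ [LRRS] and at sufficiently large transverse field [MW]. It does not vanish for $\beta J>1$ and small $\Gamma$ [LMRW]. We know of no earlier proof of real-time relaxation for (1.1) at any value of the parameters.

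For interacting lattice models, Tasaki [Ta] proves macroscopic thermalization after adding a random perturbation that acts on the whole Hilbert space. Our Hamiltonian has only two-body terms. The method of [FKLLS] has been carried over to classical orthogonally invariant spin glasses in [FMWW].

The theorems of [JP, BFS, KMS] on a spin in a reservoir require small coupling or small tunnelling, together with a regular spectral density. They do not apply here, since neither parameter is small and the self-consistent density is only known to be measurable.

We borrow incoming and outgoing fields from scattering theory [HK, GC], reflection positivity and double-commutator bounds from [DLS, KL], and the idea of determining modes from [FP].

**Notational conventions.** $\langle\cdot\rangle$ is the Gibbs average and $\mathbb E$ averages the disorder. A prime on a spin path denotes an independent replica. Constants $C,c>0$ do not depend on $N$. We write $\mathbb T=\mathbb R/\beta\mathbb Z$, $(f,g)=\int_{\mathbb T}fg$, and $\hat f(\omega)=\int_{\mathbb R}f(t)e^{-i\omega t}dt$. Kernels on $\mathbb T^2$ act as integral operators and carry the $L^2$ norm. Matrices carry the operator norm.

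## 2 Model and main results

### 2.1 Real-time dynamics and the replica overlap

Fix $\beta,\Gamma,J\in(0,\infty)$. Let $\langle A\rangle=\operatorname{Tr}(e^{-\beta H_N}A)/\operatorname{Tr}e^{-\beta H_N}$ and $A(t)=e^{itH_N}Ae^{-itH_N}$. An operator is *local* if it is a fixed operator on the first $\ell$ spins, for some $\ell$. The spin-glass order parameter is
$$r_N=N^{-2}\sum_{i,j}\mathbb E\langle Z_iZ_j\rangle^2,$$
and the model is *paramagnetic* if $r_N\to0$.

**Definition 2.1.** The model *returns to equilibrium* if, for all local $A,B,B'$,
$$\lim_{|t|\to\infty}\limsup_{N\to\infty}\ \mathbb E\big|\langle BA(t)B'\rangle-\langle BB'\rangle\langle A\rangle\big|=0 .$$

Taking $B=V^*$ and $B'=V$ describes the evolution after a local unitary or measurement $V$ is applied to the Gibbs state.

Define the spectral measure $\nu_N$ by
$$\mathbb E\langle Z_1(t)Z_1\rangle=\int e^{-i\omega t}\nu_N(d\omega).$$
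It is a *KMS measure*, meaning that $\nu_N(-d\omega)=e^{-\beta\omega}\nu_N(d\omega)$. It has mass one and second moment $4\Gamma^2$, so the sequence $(\nu_N)$ is tight.

### 2.2 DMFT equations

Let $P$ be the law of a path $\sigma:\mathbb T\to\{\pm1\}$ with uniform initial value, which flips at the points of a rate-$\Gamma$ Poisson process conditioned to have an even number of points. For a real kernel $K$, set
$$P_K(d\sigma)\propto e^{J^2(\sigma,K\sigma)/2}P(d\sigma),\qquad T(K)(\tau,\tau')=\mathbb E_{P_K}[\sigma(\tau)\sigma(\tau')]. \tag{2.1}$$
A kernel is *invariant* if it depends only on $\tau-\tau'$, and we then regard it as a function on $\mathbb T$. By Lemma A.3(a), the iterates $T^n(0)$ increase to the smallest nonnegative solution $Q_\circ$ of the Bray–Moore equation $T(Q)=Q$.

Now let $\nu$ be a KMS probability measure with finite second moment, and put
$$Q(\tau)=\int e^{-\tau\omega}\nu(d\omega)\quad(0\le\tau\le\beta),\qquad q=\nu(\{0\}).$$
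We call $\nu$ *self-consistent* if $T(Q)=Q$.

Take the bosonic Fock space over $L^2(\mathbb R,J^2\nu)$, with vacuum $\Omega_B$. Let $L_B$ be the second quantization of multiplication by $\omega$. Define the free field and its static part by
$$u(t)=a^*(e^{i\omega t})+a(e^{i\omega t}),\qquad z=a^*(1_{\{0\}})+a(1_{\{0\}}).$$
The fields $u(t)$ generate a von Neumann algebra $\mathfrak M_B$, for which $\Omega_B$ is a cyclic and separating $\beta$-KMS vector [AW].

Let the $2\times2$ matrices $M_2$ act on themselves by left multiplication. Set $\mathfrak M=M_2\otimes\mathfrak M_B$, $h=u(0)$, and
$$H_\nu=-\Gamma X-Zh+L_B .$$
We use the following known facts.

**Proposition 2.2** ([DJP, KL]).

(a) $H_\nu$ is essentially self-adjoint, and $\alpha_t(A)=e^{itH_\nu}Ae^{-itH_\nu}$ is a $W^*$-dynamics on $\mathfrak M$. The unit vector $\Omega\propto e^{-\beta H_\nu/2}(I\otimes\Omega_B)$ is cyclic and separating. It defines a $\beta$-KMS state $\varrho$.

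(b) Given spin matrices $A_j$ and imaginary times $\tau_j$, let $\lambda$ be the finite complex measure on paths such that, for bounded fields $b$, the time-ordered trace of $\exp\int_{\mathbb T}(\Gamma X+b(\tau)Z)d\tau$ with these insertions equals $2\cosh(\beta\Gamma)\int e^{(b,\sigma)}d\lambda$. The corresponding imaginary-time correlation function of $\varrho$ is
$$\int e^{J^2(\sigma,Q\sigma)/2}d\lambda\ \Big/\int e^{J^2(\sigma,Q\sigma)/2}dP .$$

(c) Let $b=z+\tilde b$, where $z\sim\mathcal N(0,J^2q)$ and $\tilde b$ is an independent centered Gaussian process with covariance $J^2(Q-q)$. Draw $\sigma\sim P$ independently, and tilt the joint law by $e^{(b,\sigma)}$. Then $(\sigma(0),b(0),z)$ has the law of the commuting operators $(Z,h,z)$ under $\varrho$.

Part (a) is the theory of unbounded perturbations of KMS states in [DJP]. Its self-adjointness hypotheses follow from Nelson's commutator theorem and $\int\omega^2d\nu<\infty$. Its integrability hypothesis holds because $h$ is Gaussian in $\Omega_B$. Parts (b) and (c) are the Feynman–Kac formula.

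Let $\mathcal D$ be the space of vectors having all exponential moments of the boson number. It is a core for each $u(t)$ and for $hX$. The Dyson series in $Zh$ converges on $\mathcal D$ and preserves it. Writing $A(t)=\alpha_t(A)$ and differentiating on $\mathcal D$ gives the DMFT equations
$$\dot Z=-2\Gamma Y,\qquad \dot Y=2\Gamma Z-2hX,\qquad h(t)=u(t)+\int_0^t\kappa(t-s)Z(s)\,ds. \tag{2.2}$$
The response kernel is given by the fluctuation-dissipation relation
$$\kappa(t)=i[u(t),u(0)]=J^2\int\sin(\omega t)(1-e^{-\beta\omega})\,\nu(d\omega). \tag{2.3}$$
The integral in (2.2) is a bounded operator, so the last identity in (2.2) holds between self-adjoint operators.

### 2.3 Continuous spectrum at every temperature

**Theorem 2.3.** Let $\beta,\Gamma,J\in(0,\infty)$, and suppose $\nu_N\to\nu$ weakly along a subsequence.

(a) For some $q\ge0$,
$$\nu=q\,\delta_0+S(\omega)\,d\omega,\qquad |1-e^{-\beta\omega}|\,S(\omega)\le\frac1{\pi J}. \tag{2.4}$$
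In particular, $\lim_{|t|\to\infty}\lim_N\mathbb E\langle Z_1(t)Z_1\rangle=q$.

(b) Along this subsequence, $q\ge\limsup r_N$. If $r_N\to0$, then $q=0$.

### 2.4 Return to equilibrium in the paramagnetic phase

**Theorem 2.4.** Suppose $r_N\to0$, possibly along a subsequence. Then $\nu_N$ converges to a self-consistent, absolutely continuous measure $\nu$ with Laplace transform $Q_\circ$. Let $(\varrho,\alpha)$ be the associated DMFT system, and use the same notation for $\ell$ independent copies of it. For all operators $A,B,B'$ on the first $\ell$ spins:

(a) For each $t\in\mathbb R$, $\langle BA(t)B'\rangle\to\varrho(B\alpha_t(A)B')$ in probability.

(b) As $|t|\to\infty$, $\varrho(B\alpha_t(A)B')\to\varrho(BB')\varrho(A)$.

**Corollary 2.5.** For all $\beta,\Gamma,J\in(0,\infty)$, the model returns to equilibrium if and only if it is paramagnetic.

By the static results cited in Section 1.2, return to equilibrium holds for $\beta J<1$ and every $\Gamma>0$, and also at sufficiently large $\Gamma$. It fails for $\beta J>1$ and small $\Gamma$. The corollary does not require knowing where the static transition lies.

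**Remark 2.6.** We take $N\to\infty$ before $t\to\infty$. We make no claim about individual eigenstates, times growing with $N$, rates of decay, or $\beta\in\{0,\infty\}$. In the glass phase we do not prove that the subsequential limit is unique.

Section 3 analyzes the imaginary-time limit, and Section 4 the long-time behavior of the DMFT system. The theorems are deduced in Section 5.

## 3 Analysis of the imaginary-time limit

The Gibbs state is represented by the measure on paths $\sigma_1,\dots,\sigma_N$ proportional to $\exp(J\sum_{i<j}G_{ij}(\sigma_i,\sigma_j))P^{\otimes N}$. We also denote its average by $\langle\cdot\rangle$. Let $\boldsymbol\sigma(\tau)\in\{\pm1\}^N$ be the configuration at time $\tau$, and define
$$Q_N=\frac1N\sum_i\sigma_i\otimes\sigma_i,\qquad R_N=\frac1N\sum_i\sigma_i\otimes\sigma_i' .$$
Then $r_N=\mathbb E\langle R_N(0,0)^2\rangle$.

**Proposition 3.1.** Every subsequence has a further subsequence along which $Q_N$ converges in law, under $\mathbb E\langle\cdot\rangle$, to a random kernel $Q$. Almost surely:

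(a) $Q$ is invariant. It is the Laplace transform of a KMS probability measure $\nu_Q$ of the form (2.4).

(b) If $r_N\to0$, then $Q=Q_\circ$ and $J\int_{\mathbb T}Q\le1$.

We do not know in advance that $Q_N$ concentrates, so even its invariance needs proof. A cavity equation will show that $Q$ depends analytically on a time shift, and reflection positivity then excludes any dependence. To obtain (2.4), we compute the response of the spins filtered through a polynomial in $G$, and use that every positive filter gives an absorptive response.

### 3.1 Preliminaries

The path measure is invariant under rotations of $\mathbb T$ and under the reflection $\theta:\tau\mapsto-\tau$. Given $\boldsymbol\sigma(0)$ and $\boldsymbol\sigma(\beta/2)$, its two halves are independent and are reflections of each other in law. Hence
$$\langle \Phi\cdot\theta\Phi\rangle\ge0\quad\text{for bounded real }\Phi\text{ depending only on times in }[0,\beta/2]. \tag{3.1}$$

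**Lemma 3.2.** Fix any coupling matrix and a unit vector $\mathbf a\in\mathbb R^N$. Let $O=\sum_i a_iZ_i$, and write $\langle O(t)O\rangle=\int e^{-i\omega t}d\mu_{\mathbf a}$. Then
$$\int_0^\infty\omega(1-e^{-\beta\omega})\,d\mu_{\mathbf a}\le2\Gamma,\qquad \big\langle(\mathbf a\cdot\boldsymbol\sigma(\tau)-\mathbf a\cdot\boldsymbol\sigma(0))^2\big\rangle\le4\Gamma\tau\quad(0\le\tau\le\beta),$$
and $\langle\|R_N-R_N(0,0)\|^2\rangle\le C/N$.

*Proof.* Since $O$ commutes with the interaction,
$$\int\omega\,d\mu_{\mathbf a}=\tfrac12\langle[O,[H_N,O]]\rangle=2\Gamma\sum_ia_i^2\langle X_i\rangle\le2\Gamma .$$
The KMS symmetry gives the first bound. The second quantity equals $2\int(1-e^{-\tau\omega})d\mu_{\mathbf a}$, and $1-e^{-\tau\omega}\le\tau\omega$. For the last claim, take $\mathbf a=\boldsymbol\sigma'(s)/\sqrt N$ to get $\langle(R_N(\tau,s)-R_N(0,s))^2\rangle\le4\Gamma\beta/N$, and then exchange the replicas. ∎

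Let $U_k$ be the Chebyshev polynomials defined by $\sum_kU_k(x)t^k=(1-xt+t^2)^{-1}$, with $U_{-1}=0$. They satisfy $xU_k=U_{k+1}+U_{k-1}$ and $|U_k|\le k+1$ on $[-2,2]$.

The norm $\|G\|$ has bounded moments and tends to $2$ in probability. By the semicircle law, $N^{-1}\operatorname{Tr}U_k(G)\to1_{\{k=0\}}$ in $L^2$. Set
$$M_{k,N}(\tau,\tau')=N^{-1}\boldsymbol\sigma(\tau)^\top U_k(G)\boldsymbol\sigma(\tau').$$
By Cauchy–Schwarz,
$$|M_{k,N}(\tau,s)-M_{k,N}(\tau',s)|^2\le\|U_k(G)\|^2\,(2-2Q_N(\tau,\tau')). \tag{3.2}$$
Together with Lemma 3.2, this bounds the expected $L^2$ moduli of continuity of $\sigma_1$ and $M_{k,N}$, so they are tight in $L^2$. For the rest of the section we pass to a subsequence along which $(\sigma_1,Q_N,M_{1,N},M_{2,N},\dots)$ converges in law to $(\sigma,Q,M_1,M_2,\dots)$. We put $M_0=Q$.

### 3.2 The cavity equation

Fix $\ell$. Let $\langle\cdot\rangle_c$ be the Gibbs average of the spins $j>\ell$ alone, with unchanged couplings. Define $Q^c,R^c$ by restricting the sums in $Q_N,R_N$ to these spins. For $i\le\ell$, the vectors $\mathbf g_i=\sqrt N(G_{ij})_{j>\ell}$ are standard Gaussian and independent of $\langle\cdot\rangle_c$.

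For a path $\varsigma$, let $\mathbf v(\varsigma)=JN^{-1/2}((\varsigma,\sigma_j))_{j>\ell}$, and let $\mathbf v'$ be the same vector for a second replica. Then
$$|\mathbf v(\varsigma)|^2=J^2(\varsigma,Q^c\varsigma)\le\beta^2J^2,\qquad \mathbf v(\varsigma)\cdot\mathbf v'(\varsigma')=J^2(\varsigma,R^c\varsigma'). \tag{3.3}$$
Restoring the $\ell$ spins reweights $\langle\cdot\rangle_c$ by
$$\mathcal Y=\int\exp\Big(\sum_{i\le\ell}\mathbf g_i\cdot\mathbf v(\varsigma_i)+J\sum_{i<j\le\ell}G_{ij}(\varsigma_i,\varsigma_j)\Big)P^{\otimes\ell}(d\varsigma). \tag{3.4}$$

Jensen's inequality gives $\mathcal Y\ge1$, and $\mathcal Z=\langle\mathcal Y\rangle_c$ has bounded moments by (3.3). For a nonnegative function $f$ of two replicas of the spins $j>\ell$, we have $\langle f\rangle_c\le\mathcal Z^2\langle f\rangle$. So convergence in probability of $Q_N$ or $R_N$ under $\mathbb E\langle\cdot\rangle$ transfers to $Q^c$ or $R^c$ under $\mathbb E\langle\cdot\rangle_c$.

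**Lemma 3.3.** Almost surely, $Q=\mathbb E[\sigma\otimes\sigma\mid Q]$, and the law of $\sigma$ given $Q$ is proportional to $e^{J^2(\sigma,Q\sigma)/2}\mu_Q(d\sigma)$. Here $\mu_Q$ is a rotation-invariant probability measure with $\mu_Q\le CP$, for a deterministic constant $C$. If $r_N\to0$, then $\mu_Q=P$.

*Proof.* Symmetry between sites gives $\mathbb E\langle\Phi(Q_N)\,\sigma_1\otimes\sigma_1\rangle=\mathbb E\langle\Phi(Q_N)Q_N\rangle$ for bounded continuous $\Phi$. This proves the first claim.

Take $\ell=1$ and write $\mathcal Z=\mathcal Z(\mathbf g)$. Shift the Gaussian vector $\mathbf g$ by $\mathbf v=\mathbf v(\sigma_1)$. This shows that the joint law of $\sigma_1$, the remaining spins and their mutual couplings has density
$$e^{|\mathbf v|^2/2}\,W(\mathbf v),\qquad W(\mathbf v)=\mathbb E_{\mathbf g}\big[1/\mathcal Z(\mathbf g+\mathbf v)\big],$$
with respect to $P\otimes\mathbb E\langle\cdot\rangle_c$. By Jensen's inequality and (3.3), $c\le W\le1$. Since $\mathcal Z\ge1$, for $|\mathbf v|,|\tilde{\mathbf v}|\le\beta J$ we have
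$$|W(\mathbf v)-W(\tilde{\mathbf v})|\le\mathbb E_{\mathbf g}|\mathcal Z(\mathbf g+\mathbf v)-\mathcal Z(\mathbf g+\tilde{\mathbf v})|\le C\Big\langle\int|(\mathbf v-\tilde{\mathbf v})\cdot\mathbf v'(\varsigma')|\,P(d\varsigma')\Big\rangle_c . \tag{3.5}$$

Let $\Lambda_N$ be the law of $(\sigma_1,Q^c)$ multiplied by $e^{-J^2(\sigma_1,Q^c\sigma_1)/2}$. It converges to the limit law $\Lambda$ weighted in the same way. The bounds on $W$ pass to the limit and give $c\,P\otimes\pi\le\Lambda\le P\otimes\pi$, where $\pi$ is a limit point of the cavity law of $Q^c$. Let $\mu_Q$ be the normalized disintegration of $\Lambda$. Then $\mu_Q\le CP$.

Apply (3.5) with $\tilde{\mathbf v}=\mathbf v(\tilde\sigma_1)$, where $\tilde\sigma_1$ is a rotation of $\sigma_1$. The function $\sigma_1-\tilde\sigma_1$ has integral zero, and $R^c$ is asymptotically a constant kernel by Lemma 3.2. By (3.3), the right side of (3.5) tends to zero in mean. So $\Lambda$ is invariant under rotating $\sigma$ alone, and $\mu_Q$ is rotation-invariant.

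If $r_N\to0$, then $R^c\to0$ and we may take $\tilde{\mathbf v}=0$. As $W(0)$ does not depend on $\sigma_1$, this gives $\mu_Q=P$. ∎

Since $P(\sigma(\tau)\ne\sigma(\tau'))\le\Gamma|\tau-\tau'|$, the kernel $Q$ is Lipschitz with a deterministic constant, and $Q(\tau,\tau)=1$. By (3.2), each $M_k$ is Hölder continuous with a deterministic constant.

### 3.3 Time-translation-invariance

**Lemma 3.4.** Almost surely, $Q$ is invariant.

*Proof.* Write $Q_s(\tau,\tau')=Q(\tau+s,\tau'+s)$. We first show that $Q_s$ is analytic in $s$, with deterministic bounds.

Fix a realization of $Q$. Define $T_\mu$ as in (2.1), with $\mu=\mu_Q$ in place of $P$ and with complex kernels allowed. By Lemma 3.3, $T_\mu(Q_s)=Q_s$ for every real $s$.

Let $\varepsilon=1/(\beta J^2)$. On the complex ball of radius $\varepsilon$ about $Q_s$, the exponent in (2.1) is bounded and its imaginary part is at most $1/2$ in absolute value. So $T_\mu$ is holomorphic there, and its values are pointwise bounded by $C$.

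Let $\Pi$ project onto trigonometric polynomials of degree at most $n$ in each variable. On the same ball,
$$\|(1-\Pi)T_\mu\|\le C\int\|(1-\Pi)(\sigma\otimes\sigma)\|\,dP,$$
and the right side tends to zero as $n\to\infty$. By Cauchy's estimate, we can choose a deterministic $n$ such that $(1-\Pi)T_\mu$ is $\frac12$-Lipschitz on the ball of radius $\varepsilon/2$.

The function $x_w=\Pi Q_w$ is a trigonometric polynomial in $w$ with bounded coefficients. Hence there is a deterministic $\eta>0$ such that $\|x_w-x_s\|\le\varepsilon/8$ for complex $w$ with $|w-s|<\eta$. For such $w$, the map
$$y\mapsto(1-\Pi)T_\mu(x_w+y)$$
is a contraction of the closed ball of radius $\varepsilon/4$ about $(1-\Pi)Q_s$. Its fixed point $y_w$ is holomorphic in $w$. By uniqueness, $y_w=(1-\Pi)Q_w$ for real $w$ near $s$. For these $w$ we thus have $Q_w=T_\mu(x_w+y_w)$, and it follows that
$$|\partial_s^mQ_s(\tau,\tau')|\le C\,m!\,\eta^{-m}\quad\text{for all }m,s,\tau,\tau'. \tag{3.6}$$

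Now fix $0<a<\beta/4$, and set
$$A(s)=Q(s-a,s+a),\qquad F(s)=\mathbb E[A(0)A(s)].$$
The function $F$ is even and $\beta$-periodic, and it is real analytic by (3.6). Rotation invariance of the law of $Q$ gives
$$F(s+t)=\mathbb E[A(-s)A(t)]=\mathbb E[\theta A(s)\cdot A(t)].$$
The variable $A^{(m)}(\beta/4)$ depends only on the restriction of $Q$ to $[0,\beta/2]^2$. Inequality (3.1) passes to the limit for bounded continuous functions of this restriction, and then extends to bounded measurable ones. Therefore $F^{(2m)}(\beta/2)\ge0$ for all $m$. The odd derivatives vanish at $\beta/2$ by symmetry.

A power series with nonnegative coefficients and finite radius of convergence is singular at its positive endpoint (Pringsheim's theorem). Since $F$ is analytic on all of $\mathbb R$, its Taylor series at $\beta/2$ converges everywhere. So $F$ is nondecreasing on $[\beta/2,\infty)$, and being periodic it is constant. Thus $\mathbb E(A(s)-A(0))^2=0$ for all $s$ and $a$. Continuity and symmetry of $Q$ finish the proof. ∎

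### 3.4 A bound on the susceptibility

For $n\ge0$, let $\omega_n=2\pi n/\beta$. Let $e_n$ be $\cos(\omega_n\tau)$, normalized in $L^2(\mathbb T)$. Since $Q$ is invariant and even, $Qe_n=\mathsf q_ne_n$ with $\mathsf q_n=\int_{\mathbb T}Q(\tau)\cos(\omega_n\tau)d\tau$.

**Lemma 3.5.** For $n\ge1$ and $k\ge0$,
$$\mathbb E[(e_n,M_ke_n)\mid Q]=J^k\mathsf q_n^{\,k+1}.$$
If $r_N\to0$, this also holds for $n=0$.

*Proof.* Write $e=e_n$ and $\mathbf x=((e,\sigma_i))_{i\le N}$, so that $|\mathbf x|^2\le N\beta$. Put $m_k=N^{-1}\mathbf x^\top U_k(G)\mathbf x=(e,M_{k,N}e)$. The Chebyshev recursion gives
$$m_{k+1}+m_{k-1}=N^{-1}\sum_{i\ne j}G_{ij}\,x_i\,(U_k(G)\mathbf x)_j .$$
Multiply by a bounded continuous function $\Phi(Q_N)$, apply $\mathbb E\langle\cdot\rangle$, and integrate by parts in $G_{ij}$. In the resulting sums, adding the terms $i=j$ costs $O(1/N)$.

By the generating function, the derivative of $U_k(G)$ in a direction $E$ is $\sum_{a+b=k-1}U_a(G)EU_b(G)$. Its contribution is
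$$\sum_{a+b=k-1}\Big(\frac{\operatorname{Tr}U_a(G)}N\,m_b+\frac{\mathbf x^\top U_a(G)U_b(G)\mathbf x}{N^2}\Big)=m_{k-1}+o(1)$$
in mean. The derivative of the Gibbs weight contributes
$$J(Q_Ne,M_{k,N}e)-J\int_{\mathbb T}\frac{\mathbf x\cdot\boldsymbol\sigma'(\tau)}N\cdot\frac{\boldsymbol\sigma'(\tau)^\top U_k(G)\mathbf x}N\,d\tau .$$

In the last integral, the second factor is at most $\sqrt\beta\,\|U_k(G)\|$ in absolute value. The first factor is $\int e(s)R_N(s,\tau)ds$. By Lemma 3.2 it tends to zero in mean square if $n\ge1$, or if $r_N\to0$. Passing to the limit,
$$\mathbb E[\Phi(Q)(e,M_{k+1}e)]=J\,\mathbb E[\Phi(Q)\,\mathsf q_n\,(e,M_ke)],$$
and the lemma follows by induction. ∎

**Lemma 3.6.** Proposition 3.1(a) holds. If $r_N\to0$, then $J\int_{\mathbb T}Q\le1$ almost surely.

*Proof.* Let $p=\sum_jp_jU_j$ be one of the countably many polynomials $1$ and $2(k+1)\pm U_k$. Each is positive on $[-2,2]$, so $p(G)\succeq0$ with probability tending to one. Put $M_p=\sum_jp_jM_j$ and $K_p=\mathbb E[M_p\mid Q]$. The law of $(Q,M_p)$ is rotation-invariant, and rotations fix $Q$. Hence $K_p$ is an invariant, even, continuous kernel.

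Let $f$ be supported in $(0,\beta/2)$. Let $\Phi$ be a bounded continuous function of the restriction of $Q_N$ to $[0,\beta/2]^2$. Apply (3.1) to each coordinate of $\Phi\int f(\tau)\,p(G)^{1/2}\boldsymbol\sigma(\tau)d\tau$ and sum over the coordinates. In the limit $\theta\Phi=\Phi$, by Lemma 3.4, so
$$\mathbb E\Big[\Phi^2\iint f(s)f(t)K_p(s+t)\,ds\,dt\Big]\ge0 .$$
The restriction determines the invariant kernel $Q$. Thus the double integral is almost surely nonnegative, simultaneously for all $f$ by separability.

By Lemma A.1, $K_p(\tau)=\int e^{-\tau\omega}\nu_p(d\omega)$ for a positive measure $\nu_p$. It is finite because $K_p$ is bounded, and it is KMS because $K_p(\beta-\tau)=K_p(\tau)$. For $p=1$ we obtain a probability measure $\nu_Q$.

For $\operatorname{Im}w>0$, define the susceptibility
$$\chi_p(w)=\int\frac{1-e^{-\beta\omega}}{\omega-w}\,\nu_p(d\omega)=\int_0^\infty\frac{2\omega(1-e^{-\beta\omega})}{\omega^2-w^2}\,\nu_p(d\omega),$$
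and write $\chi$ for the case $p=1$. The second form shows that $\operatorname{Im}\chi_p\ge0$ in the open first quadrant.

For $n\ge1$ we have $\chi_p(i\omega_n)=(e_n,K_pe_n)$. So Lemma 3.5 gives
$$\chi_p=\sum_jp_jJ^j\chi^{j+1} \tag{3.7}$$
at the points $i\omega_n$. Both sides are bounded and holomorphic on $\{\operatorname{Im}w>1\}$. These points violate the Blaschke condition, so (3.7) holds identically.

Take $w$ in the open first quadrant and put $y=J\chi(w)$. Either $\chi\equiv0$ or $\operatorname{Im}y>0$. In the second case, (3.7) with $p=2(k+1)\pm U_k$ gives
$$|\operatorname{Im}y^{k+1}|\le2(k+1)\operatorname{Im}y\quad\text{for all }k .$$
Since $\sin((k+1)\arg y)$ does not tend to zero, this forces $|y|\le1$. By reflection and continuity, $|\chi|\le1/J$ on the upper half-plane. Stieltjes inversion now shows that $(1-e^{-\beta\omega})\nu_Q$ has a density bounded by $1/(\pi J)$, which is (2.4).

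Finally, suppose $r_N\to0$, and take $p=2(k+1)-U_k$. Since $K_p\ge0$, Lemma 3.5 with $n=0$ gives $(J\mathsf q_0)^k\le2(k+1)$ for all $k$. Hence $J\mathsf q_0\le1$. ∎

### 3.5 Identification of the paramagnetic limit

*Proof of Proposition 3.1(b).* By Lemmas 3.3 and 3.6, $Q$ is a nonnegative invariant solution of $T(Q)=Q$ with $J\int Q\le1$. So $\Delta=Q-Q_\circ\ge0$.

For $s\in[0,1]$, let $T_s=T(Q_\circ+s\Delta)$. Lemma A.3(a) gives $0\le T_s\le Q$. Lemma A.3(b) gives
$$\partial_sT_s(\tau)=\frac{J^2}2\iint\Delta(a-b)\operatorname{Cov}\big(\sigma(0)\sigma(\tau),\sigma(a)\sigma(b)\big)\,da\,db\le J^2(T_s*\Delta*T_s)(\tau).$$
Integrating in $s$ and $\tau$,
$$\int\Delta\le\Big(\int\Delta\Big)\int_0^1\Big(J\int T_s\Big)^2ds .$$
We have $J\int T_s\le1$ for all $s$. If $\Delta\ne0$, this inequality is strict for $s$ near $0$, because $T_0=Q_\circ$. That is a contradiction, so $Q=Q_\circ$. ∎

## 4 Long-time analysis of the DMFT system

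In this section $\nu$ is a self-consistent KMS probability measure of the form (2.4), with finite second moment.

**Proposition 4.1.** (a) For every $A\in\mathfrak M$, as $|t|\to\infty$, $\alpha_t(A)$ converges weakly to the conditional expectation of $A$ given $z$ under $\varrho$.

(b) If $J\int_{\mathbb T}Q\le1$, then $q=0$. Hence $\alpha_t(A)\to\varrho(A)$ weakly.

The idea is that a long-time limit point commutes with both the incoming and the outgoing bath field. The difference of these fields is $\kappa*Z$. By self-consistency, it contains every nonzero frequency of $Z$. This will force the limit point into the center of $\mathfrak M$, where only the static field remains.

### 4.1 Incoming and outgoing fields

Define $L$ by $e^{itL}A\Omega=\alpha_t(A)\Omega$. Put $\zeta=Z\Omega$ and $\xi=h\Omega$, the latter being well defined by Proposition 2.2(c). By Proposition 2.2(b) and self-consistency, the spectral measure of $L$ in $\zeta$ is $\nu$.

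By the Riemann–Lebesgue lemma, $e^{itL}\zeta$ converges weakly to $1_{\{0\}}(L)\zeta$. Since $\Omega$ is cyclic for the commutant $\mathfrak M'$, the bounded family $Z(t)$ converges weakly to a self-adjoint, $\alpha$-invariant $Z_\infty\in\mathfrak M$. It satisfies $\varrho(Z_\infty^2)=q$.

By (2.3),
$$\hat\kappa(\omega)=-2\pi iJ^2(1-e^{-\beta\omega})S(\omega).$$
This function is integrable, and it is bounded by (2.4). So $\kappa\in L^2$ and $\kappa(t)\to0$ as $|t|\to\infty$. Moreover,
$$\hat\kappa\ne0\quad\nu\text{-almost everywhere on }\mathbb R\setminus\{0\}. \tag{4.1}$$

Let $\mathfrak B$ be the set of weak limit points of $\alpha_t(A)$ as $|t|\to\infty$, over all $A\in\mathfrak M$. This set is $\alpha$-invariant and contains $Z_\infty$.

**Lemma 4.2.** Every $B\in\mathfrak B$ commutes with $Z-Z_\infty$.

*Proof.* We denote the Hilbert space inner product by $\langle\cdot,\cdot\rangle$. For $A\in\mathfrak M$, $D\in\mathfrak M'$ and a vector $\psi$, set
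$$c_D(A,\psi)=\langle A^*\Omega,D\psi\rangle-\langle D^*\psi,A\Omega\rangle .$$
This expression is real-linear in $\psi$, and
$$|c_D(A,\psi)|\le\|D\|\,\|\psi\|\,(\|A\Omega\|+\|A^*\Omega\|),\qquad c_D(\alpha_{-t}(A),\psi)=c_{D_t}(A,e^{itL}\psi), \tag{4.2}$$
where $D_t=e^{itL}De^{-itL}\in\mathfrak M'$. If $O$ is self-adjoint and affiliated with $\mathfrak M$, and both $\Omega$ and $A\Omega$ lie in its domain, then
$$c_D(A,O\Omega)=\langle D^*\Omega,[A,O]\Omega\rangle. \tag{4.3}$$

*Step 1: the asymptotic fields.* By (2.2), $\Omega$ lies in the domain of $u(s)$, and
$$u(s)\Omega=e^{isL}\xi-\int_0^s\kappa(s-r)e^{irL}\zeta\,dr .$$
Fix a real function $f$ with $\hat f\in C_c^\infty(\mathbb R\setminus\{0\})$. Let $\kappa_\pm(t)=\kappa(t)1_{\{\pm t>0\}}$ and $\varphi_\pm=f*\kappa_\pm$. Define
$$\psi(t)=\int f(t-s)\,u(s)\Omega\,ds .$$
Treating $s>0$ and $s<0$ separately, Fubini's theorem gives
$$e^{-itL}\psi(t)=\hat f(L)\xi-\int_{-\infty}^t\varphi_+(s)e^{-isL}\zeta\,ds+\int_t^\infty\varphi_-(s)e^{-isL}\zeta\,ds .$$

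Since $\hat f$ vanishes near zero, $f$ is the derivative of a Schwartz function. So $\varphi_\pm$ are derivatives of $H^1$ functions, and Lemma A.4 applies. It shows that, in norm as $t\to\pm\infty$,
$$e^{-itL}\psi(t)\to\xi_\pm:=\hat f(L)\xi\mp\hat\varphi_\pm(L)\zeta,\qquad\text{and}\qquad\xi_--\xi_+=(\hat f\hat\kappa)(L)\zeta. \tag{4.4}$$

*Step 2: decay of commutators.* Let $A=A_0\otimes\exp(i\sum_j\lambda_ju(s_j))$, with $A_0\in M_2$ and a finite real sum in the exponent. Then $A$ preserves the domain of $u(s)$, and
$$[u(s),A]=\sum_j\lambda_j\kappa(s-s_j)\,A .$$
By (4.3), $c_D(A,u(s)\Omega)\to0$ as $|s|\to\infty$, uniformly over $\|D\|\le1$. The same then holds for $c_D(A,\psi(t))$. By (4.2) and (4.4),
$$c_D(\alpha_{-t}(A),\xi_\pm)\to0\quad\text{as }t\to\pm\infty .$$

By the spectral theorem, each of these two functions of $t$ is the Fourier transform of a finite complex measure. Lemma A.2 shows that each tends to zero in *both* time directions.

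The operators $A$ considered here span a strongly$^*$ dense subalgebra of $\mathfrak M$. The first bound in (4.2) is unchanged by $\alpha_t$, so the decay extends to all $A\in\mathfrak M$. Hence $c_D(B,\xi_\pm)=0$ for every $B\in\mathfrak B$. Subtracting,
$$c_D\big(B,(\hat f\hat\kappa)(L)\zeta\big)=0. \tag{4.5}$$

*Step 3: removing the kernel.* For $\varepsilon>0$, the function $1_{\{|\hat\kappa|>\varepsilon,\ \omega\ne0\}}/\hat\kappa$ is bounded, and it changes to its conjugate under $\omega\mapsto-\omega$. It can therefore be approximated in $L^2(\nu)$ by functions $\hat f$ as in Step 1. Letting $\varepsilon\to0$ and using (4.1), we can make $\hat f\hat\kappa\to1_{\{\omega\ne0\}}$ in $L^2(\nu)$.

Then (4.5) gives $c_D(B,(Z-Z_\infty)\Omega)=0$ for all $D\in\mathfrak M'$. By (4.3), $[B,Z-Z_\infty]\Omega=0$. The lemma follows because $\Omega$ is separating. ∎

### 4.2 Limit points are central

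*Proof of Proposition 4.1(a).* Let $B\in\mathfrak B$. By Lemma 4.2 and the invariance of $\mathfrak B$, it commutes with $Z(t)-Z_\infty$ for every $t$. Differentiating with (2.2) and using $\Gamma\ne0$, it commutes with $Y$.

In particular $Z_\infty$ commutes with $Y$, so
$$[Y,Z-Z_\infty]=[Y,Z]=2iX .$$
Thus $B$ commutes with $X$, and also with $Z=-iXY$. By invariance of $\mathfrak B$, it commutes with all three spin operators at all times.

For $\psi,\psi'\in\mathcal D$, differentiate $\langle\psi',BY(t)\psi\rangle=\langle Y(t)\psi',B\psi\rangle$ at $t=0$. By (2.2),
$$\langle\psi',BhX\psi\rangle=\langle hX\psi',B\psi\rangle .$$
As $\mathcal D$ is a core for $hX$, the operator $B$ commutes with $hX$, and hence with $h$. By invariance it commutes with every $h(t)$, and by (2.2) with every $u(t)$. So $B$ lies in the center of $\mathfrak M$, which is the center of $\mathfrak M_B$.

This center consists of the functions of $z$. Indeed, $z$ is the time average of $u(t)$ and commutes with all $u(s)$. Conversely, a central element $E$ is fixed by any KMS dynamics, so $E\Omega_B\in\ker L_B$. Because $\nu$ has no atom away from zero, this kernel is the Fock space over $\mathbb C1_{\{0\}}$. It is generated from $\Omega_B$ by functions of $z$, and $\Omega_B$ is separating. So $E$ is a function of $z$.

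Finally, $\varrho(E\alpha_t(A))=\varrho(EA)$ for every central $E$ and every $t$. This identifies every weak limit point of $\alpha_t(A)$ as the conditional expectation of $A$ given $z$. ∎

### 4.3 The scalar channel

*Proof of Proposition 4.1(b).* Suppose $q>0$, and put $\bar\sigma=\int_{\mathbb T}\sigma$. Integrating out $\tilde b$ in Proposition 2.2(c) shows that $\sigma\sim P_Q$ and
$$z\mid\sigma\ \sim\ \mathcal N(J^2q\,\bar\sigma,\ J^2q).$$
Thus the static field is a noisy observation of $\bar\sigma$. The posterior law of $\sigma$ is proportional to $e^{z\bar\sigma}P_{Q-q}(d\sigma)$.

Let $m(z)=\mathbb E[\bar\sigma\mid z]$. By part (a) and rotation invariance, $Z_\infty=m(z)/\beta$. Since $\varrho(Z_\infty^2)=q$, we obtain the replica-symmetric equation
$$\beta^2q=\mathbb E\,m(z)^2. \tag{4.6}$$

Let $v=\mathbb E_{P_Q}\bar\sigma^2$ and $\tilde v=\mathbb E_{P_{Q-q}}\bar\sigma^2$. By self-consistency, $v=\beta\int Q\le\beta/J$. The measure $P_{Q-q}$ is $P_Q$ tilted by $e^{-J^2q\bar\sigma^2/2}$, a strictly decreasing function of the nonconstant variable $\bar\sigma^2$. Hence $\tilde v<v$.

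Since $Q-q\ge0$, Lemma A.3(c) shows that the odd function $m$ is concave on $[0,\infty)$. As $m'(0)=\tilde v$, we get $m(z)^2\le\tilde v\,z\,m(z)$. Then (4.6) gives
$$\beta^2q\le\tilde v\,\mathbb E[z\bar\sigma]=\tilde v\,J^2q\,v<J^2v^2q\le\beta^2q,$$
a contradiction. So $q=0$, and the center of $\mathfrak M$ is trivial. ∎

## 5 Completing the proofs

*Proof of Theorem 2.3.* For $0<\tau<\beta$,
$$\mathbb E\langle Q_N(\tau,0)\rangle=\int e^{-\tau\omega}d\nu_N .$$
The right side converges to $\int e^{-\tau\omega}d\nu$, since $\int e^{-\beta\omega}d\nu_N=1$ gives uniform integrability. By Proposition 3.1(a) and uniqueness of Laplace transforms, $\nu=\mathbb E\,\nu_Q$. This proves (2.4), and the Riemann–Lebesgue lemma completes (a).

If $r_N\to0$, then Proposition 3.1(b) shows that $\nu$ has Laplace transform $Q_\circ$, with $J\int Q_\circ\le1$. So $\nu$ is self-consistent, and its second moment is at most $4\Gamma^2$. Proposition 4.1(b) gives $q=0$.

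The lower bound on $q$ is an inequality of Mazur type [Ma]. Let $\mathbf a$ be a top unit eigenvector of the positive semidefinite matrix $\Sigma=(\langle Z_iZ_j\rangle)$. The mass of $\mu_{\mathbf a}$ is
$$\|\Sigma\|\ge\operatorname{Tr}\Sigma^2/\operatorname{Tr}\Sigma=N^{-1}\operatorname{Tr}\Sigma^2 .$$
By Lemma 3.2 and the KMS symmetry, at most a constant $C_\varepsilon$ of this mass lies outside $[-\varepsilon,\varepsilon]$.

The sum of these spectral measures over an orthonormal basis does not depend on the basis, and its expectation is $N\nu_N$. Hence
$$\nu_N([-\varepsilon,\varepsilon])\ge r_N-C_\varepsilon/N .$$
Let $N\to\infty$ and then $\varepsilon\to0$. ∎

*Proof of Theorem 2.4.* The claims about $\nu$ were just proved, since every subsequential limit has Laplace transform $Q_\circ$. By multilinearity we may assume that $A,B,B'$ are tensor products of single-spin operators. Part (b) then follows from Proposition 4.1(b), applied in each factor.

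For (a), we begin with imaginary times. Use the $\ell$-spin cavity construction of Section 3.2. An imaginary-time correlation function of $B,A,B'$ equals
$$\langle\mathcal Y_\lambda\rangle_c/\langle\mathcal Y\rangle_c,$$
where $\mathcal Y_\lambda$ is (3.4) with $P^{\otimes\ell}$ replaced by the product $\lambda$ of the measures in Proposition 2.2(b).

By Proposition 3.1(b) and Lemma 3.2, $Q^c\to Q_\circ$ and $R^c\to0$ in probability under $\mathbb E\langle\cdot\rangle_c$. Integrate over the $\mathbf g_i$ using (3.3). The couplings among the first $\ell$ spins add only $O(1/N)$ to the exponent. We obtain
$$\mathbb E\langle\mathcal Y_\lambda\rangle_c\to I_\lambda:=\int\exp\Big(\frac{J^2}2\sum_{i\le\ell}(\varsigma_i,Q_\circ\varsigma_i)\Big)d\lambda,\qquad \mathbb E|\langle\mathcal Y_\lambda\rangle_c|^2\to|I_\lambda|^2,$$
where the second limit uses $R^c\to0$. So the ratio converges in probability to the correlation function in Proposition 2.2(b).

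To pass to real times, let
$$F_N(w_1,w_2)=\langle B(w_1)\,A\,B'(w_2)\rangle,$$
and let $F$ be the corresponding function for $\varrho$. By Hölder's inequality and its KMS analogue, these functions are holomorphic and bounded by $\|A\|\|B\|\|B'\|$ on the tube
$$\operatorname{Im}w_1<0<\operatorname{Im}w_2,\qquad\operatorname{Im}w_2-\operatorname{Im}w_1<\beta .$$
They are continuous up to its boundary.

We have shown convergence in probability at purely imaginary points. Every subsequence has a further subsequence along which this convergence is almost sure on a countable dense set of such points. Vitali's theorem then gives convergence throughout the tube. For a test function $\phi$ on $\mathbb R^2$ with $\hat\phi\in C_c^\infty$, shifting the contour yields
$$\int_{\mathbb R^2}F_N\phi\to\int_{\mathbb R^2}F\phi\quad\text{in probability}. \tag{5.1}$$

It remains to check equicontinuity. For $i\le\ell$, let $h_i=J\sum_{j>\ell}G_{ij}Z_j$. Since $\mathcal Z\ge1$,
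$$\mathbb E\langle h_i^2\rangle\le\mathbb E\langle h_i(0)^2\,\mathcal Y\rangle_c\le C,$$
where $h_i(0)$ is the corresponding function of the paths at time zero. The commutator $[H_N,B]$ is the sum of $-\sum_{i\le\ell}h_i[Z_i,B]$ and an operator whose norm has bounded moments. The same holds for $B'$. By Cauchy–Schwarz in the Gibbs state, $F_N$ is Lipschitz on $\mathbb R^2$, with a constant of bounded expectation.

Taking $\phi$ in (5.1) to be an approximate identity gives $F_N\to F$ in probability at each real point. Since $\langle BA(t)B'\rangle=F_N(-t,-t)$, this proves (a). ∎

*Proof of Corollary 2.5.* If $r_N\to0$, apply Theorem 2.4. Part (a) also gives the limits of $\langle A\rangle$ and $\langle BB'\rangle$, and all the variables are bounded. So Definition 2.1 holds.

Otherwise, choose a subsequence along which $r_N\to r>0$ and $\nu_N$ converges. Take $A=B'=Z_1$ and $B=1$. Spin-flip symmetry gives $\langle Z_1\rangle=0$. By Theorem 2.3, along this subsequence,
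$$\lim_{t\to\infty}\lim_N\mathbb E\langle Z_1(t)Z_1\rangle\ge r .$$
So Definition 2.1 fails. ∎

## Appendix A. Auxiliary lemmas

**Lemma A.1** ([Wi, Ch. VI]). Let $K$ be continuous on $(0,\beta)$. Suppose $\iint f(s)f(t)K(s+t)\,ds\,dt\ge0$ for all real continuous $f$ compactly supported in $(0,\beta/2)$. Then $K(\tau)=\int e^{-\tau\omega}\nu(d\omega)$ on $(0,\beta)$ for a unique positive measure $\nu$ on $\mathbb R$.

**Lemma A.2** (Rajchman). If the Fourier transform of a finite complex measure $m$ on $\mathbb R$ tends to zero at one of $\pm\infty$, then it does so at the other.

*Proof.* Decay in a given direction is preserved under multiplication of $m$ by characters and under limits in total variation. Trigonometric polynomials are dense in $L^1(|m|)$, so decay in that direction holds for $m$ if and only if it holds for $|m|$. The transform of $|m|$ has even modulus. ∎

**Lemma A.3.** Let $K\ge0$ be a bounded continuous kernel.

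(a) $T(K)$ is nonnegative, and it is pointwise nondecreasing in $K$.

(b) Under $P_K$, with $\sigma_a=\sigma(a)$,
$$\operatorname{Cov}(\sigma_a\sigma_b,\sigma_c\sigma_d)\le\mathbb E[\sigma_a\sigma_c]\,\mathbb E[\sigma_b\sigma_d]+\mathbb E[\sigma_a\sigma_d]\,\mathbb E[\sigma_b\sigma_c].$$

(c) The mean of $\bar\sigma$ under the law proportional to $e^{z\bar\sigma}P_K$ is concave in $z\ge0$.

*Proof.* Sampled on a regular grid, $P$ is a ferromagnetic Ising ring. Replacing the integrals in the exponent by Riemann sums gives finite Ising ferromagnets, whose correlations converge to those above by dominated convergence. For these models, the three statements are the Griffiths, Lebowitz and GHS inequalities [GJ, Ch. 4]. ∎

**Lemma A.4.** Let $\nu$ be a finite measure of the form (2.4), and let $\varphi=\psi'$ with $\psi\in H^1(\mathbb R)$. As $a\to-\infty$ and $b\to\infty$, the functions $\int_a^b\varphi(s)e^{-i\omega s}ds$ converge in $L^2(\nu)$. The limit equals $\hat\varphi$ Lebesgue-almost everywhere, and it vanishes at $\omega=0$.

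*Proof.* On $\{|\omega|>1\}$, the measure $\nu$ has a bounded density, and the claim follows from Plancherel's theorem. On $[-1,1]$, write the integral as
$$\big[\psi(s)e^{-i\omega s}\big]_a^b+i\omega\int_a^b\psi(s)e^{-i\omega s}ds .$$
The boundary terms tend to zero uniformly in $\omega$. The measure $\omega^2\nu(d\omega)$ has a bounded density on $[-1,1]$, so Plancherel's theorem applies to the remaining term. ∎
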